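\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Ga}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lg}{\langle}
\newcommand{\Rg}{\rangle}
\newcommand{\ff}{\mathbf f}

\title[Failure of the null condition]{Failure of the null condition for 2D quasilinear waves with multiple speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional systems of quasilinear wave equations with several propagation speeds. We show that the null condition, which gives small data global existence in three dimensions, does not do so in the plane. For any two distinct speeds we construct a quadratic system, built from the null form $Q_{12}$ alone, for which arbitrarily small, smooth, compactly supported data of size $\ve$ blow up by time $C\ve^{-2}\log^2(1/\ve)$. We prove a lower bound of the same order for every system satisfying the null condition, so this is the sharp lifespan of the class. We also construct global solutions whose energy reaches the size $\exp(c\ve\sqrt t)$ along a sequence of times. The cause is an instability which is invisible at every order of perturbation theory: a slow wave forms a moving waveguide that traps and amplifies a fast wave.
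\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following system of quasilinear wave equations:
\begin{equation}\label{eq:sys}
\begin{cases}
\square_{c_I}u^I=g^{ij}_{IJ}(\pa u)\pa_{ij}u^J+h_I(\pa u),\qquad t>0,\ x\in\R^2,\ 1\le I\le N,\\
(u,\pa_tu)|_{t=0}=\ve d .
\end{cases}
\end{equation}
Here $\square_c=\pa_{tt}-c^2\Delta$, $\square=\square_1$, and $c_I>0$. Repeated indices other than $I$ are summed, and $\pa_0=\pa_t$. The coefficients are smooth, $g^{ij}_{IJ}=g^{ji}_{IJ}=g^{ij}_{JI}$, $g(0)=0$, and $h$ vanishes to second order at $0$. Write the quadratic part of the right side as
\begin{equation}\label{eq:quad}
g^{kij}_{IJK}\pa_ku^K\pa_{ij}u^J+h^{ij}_{IJK}\pa_iu^J\pa_ju^K .
\end{equation}
The null condition for multiple speeds requires
\begin{equation}\label{eq:null}
g^{kij}_{IJK}X_kX_iX_j=h^{ij}_{IJK}X_iX_j=0\quad\text{if } c_I=c_J=c_K \text{ and } X_0^2=c_I^2(X_1^2+X_2^2).
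\end{equation}
The form $Q(v,v')=\pa_1v\,\pa_2v'-\pa_2v\,\pa_1v'$, usually called $Q_{12}$, is null for all speeds at once. Thus every system
\begin{equation}\label{eq:Qsys}
\square_{c_I}u^I=\sum_{J}\sum_{k=1}^2A^I_{Jk}\,Q(u^J,\pa_ku^I)+\sum_{J,K}B^I_{JK}\,Q(u^J,u^K)
\end{equation}
with constant $A,B$ is of the form \eqref{eq:sys} and satisfies \eqref{eq:null}. It also satisfies every cubic null condition, since it has no cubic terms.

Let $\mathcal D$ be the Fr\'echet space of real smooth data $d=(d_0,d_1)$ supported in $\{|x|\le1\}$, and put $\|d\|_m=\|d_0\|_{H^{m+1}}+\|d_1\|_{H^m}$. The lifespan $T(\ve d)$ is the supremum of all $T$ such that \eqref{eq:sys} has a smooth solution on $[0,T]\times\R^2$. We set
\[
T_m(\ve)=\inf\{T(\ve d):\ d\in\mathcal D,\ \|d\|_m\le1\},\qquad \tau_\ve=\ve^{-2}\log^2(1/\ve).
\]
The following is our main theorem.

\begin{thm}[Blow-up under the null condition]\label{thm:main}
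Let $0<c<1$. There is a system \eqref{eq:Qsys} with speeds $c_I\in\{c,1\}$, and a number $\ve_0>0$, with the following properties.
\begin{enumerate}[\rm(i)]
\item For every $m$ there is $C_m$ such that $T_m(\ve)\le C_m\tau_\ve$ for all sufficiently small $\ve>0$.
\item Let $\nu(\ve)$ be any function tending to infinity as $\ve\to0$. There is a fixed $d\in\mathcal D$ such that $T(\ve d)<\infty$ for all $\ve$ in an open dense subset of $(0,\ve_0)$, and $T(\ve d)\le\nu(\ve)\tau_\ve$ along a sequence $\ve\to0$.
\end{enumerate}
\end{thm}

In three dimensions, \eqref{eq:null} implies small data global existence. This is due to Klainerman \cite{Kl86} and Christodoulou \cite{Ch86} for one speed, and to Yokoyama \cite{Yo00} and Sideris and Tu \cite{ST01} for several speeds. In two dimensions the energy method gives the lifespan $\ve^{-2}$ without any structure. For one speed, Alinhac \cite{Al01} proved global existence under quadratic and cubic null conditions; see \cite{Ka17,Zh19} for extensions. For several speeds, Hoshiga and Kubo \cite{HK00} treated cubic nonlinearities (see also \cite{Hi13}), and Hoshiga \cite{Ho06,Ho17} admitted quadratic terms under further restrictions. Lei \cite[Section 1]{Lei16} listed global well-posedness of two-dimensional nonrelativistic wave systems under null conditions as an open problem.

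The top-order energy in Alinhac's theorem was allowed to grow. Cheng, Li and Xu \cite{CLX} showed that it stays bounded for a class of strong null forms, and Dong, LeFloch and Lei \cite{DLL} and Li \cite{Li} did so for all quasilinear null forms. The arguments of \cite{CLX,CLXZ,Li} avoid Lorentz boosts, with systems of several speeds as a stated motivation. Theorem \ref{thm:main} shows that for such systems the general question has a negative answer. Ohta's earlier counterexample with different speeds \cite{Oh03} is three-dimensional and relies on undifferentiated factors of $u$.

The time scale in Theorem \ref{thm:main} is the correct one for the whole class.

\begin{thm}[Matching lower bound]\label{thm:lower}
Suppose that \eqref{eq:sys} satisfies \eqref{eq:null}. Then
\[
\lim_{m\to\infty}\,\liminf_{\ve\to0}\frac{T_m(\ve)}{\tau_\ve}=\infty,\qquad\text{and}\qquad
\lim_{\ve\to0}\frac{T(\ve d)}{\tau_\ve}=\infty\quad\text{for every } d\in\mathcal D.
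\]
\end{thm}

In particular the system of Theorem \ref{thm:main} has $T_m(\ve)\sim\tau_\ve$ for each large $m$, and the factor $\nu$ in part (ii) cannot be replaced by a constant. The uniform energy bound also fails for systems whose small solutions are global, already for the energy of lowest order.

\begin{thm}[Blow-up at infinity]\label{thm:growth}
Let $0<c<1$. The following holds for the system \eqref{eq:model} below, which has the form \eqref{eq:Qsys}. For each $d\in\mathcal D$ and small $\ve$ the solution is global, and $\|\pa u(t)\|_2\le C\ve\exp(C\ve\sqrt t)$ with $C=C(d)$. There are $d\in\mathcal D$ and $\ve_0>0$ such that, for all $\ve$ in a dense $G_\delta$ subset of $(0,\ve_0)$, the solution is global and
\[
\limsup_{t\to\infty}\frac{\log\|\pa u(t)\|_2}{\ve\sqrt t}\ge\frac{\sqrt{1-c^2}}{16}.
\]
\end{thm}

The system in question consists of eight equations:
\begin{equation}\label{eq:model}
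\begin{cases}
\square_cw^j=0,\qquad 1\le j\le6,\\
\square y=Q(w^4,w^5),\\
\square\phi=Q(w^1,\pa_2\phi)-Q(w^2,\pa_1\phi)+Q(w^3,\phi)+Q(w^6,y).
\end{cases}
\end{equation}
For Theorem \ref{thm:main} we add the equation
\begin{equation}\label{eq:z}
\square z=Q(z,\pa_2z)+Q(\phi,\pa_2\phi),
\end{equation}
and adjoin first derivatives as unknowns to reach the form \eqref{eq:Qsys}.

\begin{rem}
Every coefficient of the formal expansion $u\sim\sum\ve^ku_k$ obeys the decay estimate $t^{-1/2}$ of a free wave, up to a factor $t^{0+}$ (Lemma \ref{lem:taylor}). The instability is therefore not seen by any finite number of iterations.
\end{rem}

\begin{rem}
The coupling in \eqref{eq:model}--\eqref{eq:z} goes in one direction only. We make no claim about variational systems such as elastodynamics, and we have not tried to minimize the number of equations.
\end{rem}

The proof of Theorem \ref{thm:main} has four steps, which we describe informally.

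Step 1. Trapping. Take $(w^1,w^2)=\ve\na W$ with $W$ radial, and let $q=r-ct$. A fast ray tangent to the slow cone $q=0$ normally leaves it, because of a centrifugal force of size $1/t$. We choose $W$ so that the ray obeys, to leading order,
\[
\ddot q=-(1-c^2)^2\ve t^{-\frac12}q+O(1/t).
\]
Once $\ve\sqrt t\gg1$ the first term wins, and the ray stays on the slow cone. In three dimensions the corresponding coefficient would be $\ve/t$, which is too weak.

Step 2. Amplification. The trapped ray crosses the radial direction at a fixed angle, so $Q(w^3,\phi)$ has no cancellation along it. This term produces growth at the rate $\ve t^{-1/2}$. We capture it with a Gaussian beam of angular frequency $\ell\approx\exp(\kappa\ve\sqrt T)$ on $[T/2,T]$.

Step 3. Reaching the waveguide. Rays issuing from the unit disk become almost radial, so they cannot start the trapped mode. Instead we let three slow packets $w^4,w^5,w^6$ meet at one point of the waveguide. Their covectors span $\R^3$, and their interaction creates the required frequency. Small data in $H^n$ lose a factor $\ell^{-3n-O(1)}$, which the growth absorbs when $\kappa$ is small.

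Step 4. Blow-up. The identity $\int x_1Q(v,\pa_2v)\,dx=\|\pa_2v\|_2^2$ shows that \eqref{eq:z} has no smooth solution once $\phi$ exceeds a fixed power of $t$. This occurs when $\ve\sqrt t\sim\log(1/\ve)$.

The beam construction follows Ralston \cite{Ra82} (see also \cite{Sb15}); here all constants must be polynomial in $T$. New singularities from three interacting waves go back to Rauch and Reed \cite{RR82}, and the use of wave interactions as artificial point sources to Kurylev, Lassas and Uhlmann \cite{KLU18}. Step 4 uses the test function method \cite{MP01}. Anderson and Zbarsky \cite{AZ} used geometric optics to prove linear instability of certain plane waves of semilinear null systems. Their background has infinite energy, whereas ours is small and has compactly supported data.

Section 2 contains two linear lemmas, and Section 3 proves Theorem \ref{thm:lower}. In Section 4 we derive Theorems \ref{thm:main} and \ref{thm:growth} from an amplification estimate, which is proved in Section 5.

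\section{Preliminaries}

\subsection*{Notation}
We use polar coordinates $(r,\theta)$ and write $\Lg a\Rg=(1+a^2)^{1/2}$, $\|\cdot\|_p=\|\cdot\|_{L^p(\R^2)}$,
\[
L_0=t\pa_t+r\pa_r,\qquad \Ga=(\pa_t,\pa_1,\pa_2,\pa_\theta,L_0),\qquad \pa_\pm=\pa_t\pm\pa_r .
\]
The symbols $\lesssim$ and $\sim$ have their usual meaning. We write $A\preceq B$ if $|A|\le C_\eta\Lg t\Rg^\eta B$ for every $\eta>0$. We shall use the classical bound $\|\pa^\beta v(t)\|_\infty\lesssim\Lg t\Rg^{-1/2}\|d\|_{|\beta|+2}$ for free waves with data $d\in\mathcal D$.

Put $q_I=r-c_It$ and $\mathcal C_I=\{t\ge1,\ |q_I|\le\delta_0t\}$. Here $4\delta_0$ is the least of the numbers $c_J$ and the nonzero numbers $|c_J-c_K|$. The following two classes consist of smooth functions supported in $\{|x|\le1+t\max c_J\}$. We say $v\in\mathcal X_I$ if for all $\alpha$
\begin{equation}\label{eq:X}
\Ga^\alpha v\preceq1,\qquad \pa\Ga^\alpha v\preceq\Lg t\Rg^{-\frac12}\Lg q_I\Rg^{-\frac12}.
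\end{equation}
We say $F\in\mathcal Y_I$ if for all $\alpha$
\begin{equation}\label{eq:Y}
\Ga^\alpha F\preceq\Lg t\Rg^{-1}\sum_J\Lg q_J\Rg^{-1}\ \text{ everywhere},\qquad
\Ga^\alpha F\preceq t^{-\frac32}\Lg q_I\Rg^{-\frac12}\ \text{ in }\mathcal C_I .
\end{equation}

\begin{lem}[Decay estimates]\label{lem:decay}
If $\square_{c_I}v=F\in\mathcal Y_I$ and $v$ has data in $\mathcal D$, then $v\in\mathcal X_I$. Each constant in \eqref{eq:X} is controlled by finitely many constants in \eqref{eq:Y} and one Sobolev norm of the data.
\end{lem}

\begin{proof}
Rescale time so that $c_I=1$, and write $q=r-t$. Bounded time intervals are covered by the energy inequality, so let $t\ge1$. Since $\square\Ga^\alpha v\in\mathcal Y_I$, every bound obtained for $v$ holds for all $\Ga^\alpha v$. We use this without further comment.

\emph{The $L^2$ bound.} For small $\eta>0$ we have $|\sin(t|\xi|)|/|\xi|\le t^\eta|\xi|^{\eta-1}$. Also $\||\na|^{\eta-1}F\|_2\lesssim\|F\|_p\preceq1$, where $1/p=1-\eta/2$. Duhamel's formula gives
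\begin{equation}\label{eq:L2}
\|v(t)\|_2\preceq t .
\end{equation}

\emph{The interior.} As in \cite{KS96}, we trade time derivatives for $L_0$. Fix $t$ and put $\tilde x=x/t$, $\sigma=r/t$, $D=x\cdot\na=\sigma\pa_\sigma$. From $t\pa_t=L_0-D$ we get
\begin{equation}\label{eq:self}
(D^2+D-\Delta_{\tilde x})v=t^2F+2DL_0v-(L_0^2-L_0)v .
\end{equation}
Let $\sigma_0=\frac14\min c_J$. On $\{\sigma\le2\sigma_0\}$ the left side is uniformly elliptic and $t^2F\preceq1$. By \eqref{eq:L2}, $\|v\|_{L^2(d\tilde x)}\preceq1$. Interior elliptic estimates on shrinking disks now bound $v$ successively in $H^1$, $H^2$ and $W^{2,4}\subset C^1$, in the variable $\tilde x$. Hence $|v|+t|\pa v|\preceq1$ for $\sigma\le\sigma_0$.

\emph{The region $\sigma\ge\sigma_0$.} Here \eqref{eq:self} gives
\[
\pa_\sigma\big[(\sigma^2-1)\pa_\sigma v-\sigma^{-1}v-2\sigma L_0v\big]=t^2F+O(|\Ga^{\le2}v|).
\]
By \eqref{eq:L2} and Sobolev's inequality on the circle, $\|\Ga^\alpha v\|_{L^2_\sigma}\preceq1$ uniformly in $\theta$. By \eqref{eq:Y}, $\|t^2F\|_{L^1_\sigma}\preceq1$. Integrating from the outer edge of the support, we find
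\begin{equation}\label{eq:ode}
(\sigma^2-1)\pa_\sigma v\preceq1+|\Ga^{\le1}v| .
\end{equation}
So $\|\pa_\sigma((\sigma^2-1)v)\|_{L^2_\sigma}\preceq1$, and integration from $\sigma=1$ gives $v\preceq|\sigma-1|^{-1/2}$. Returning to \eqref{eq:ode}, we obtain $|v|+t|\pa v|\preceq1$ outside $\mathcal C_I$ and on its boundary. For $|q|\le1$ we use \eqref{eq:L2} and the Sobolev inequality $r^{1/2}|v|\lesssim\|\pa_r^{\le1}\pa_\theta^{\le1}v\|_2$. Altogether
\begin{equation}\label{eq:rough}
v\preceq t^{\frac12}\Lg q\Rg^{-\frac12}\qquad\text{in }\mathcal C_I .
\end{equation}

\emph{Near the cone.} In $\mathcal C_I$, by \eqref{eq:Y} and \eqref{eq:rough},
\[
\pa_+\pa_-(r^{\frac12}v)=r^{\frac12}F+r^{-\frac32}\big(\pa_\theta^2v+\tfrac14v\big)\preceq t^{-1}\Lg q\Rg^{-\frac12}.
\]
A line $q=\mathrm{const}$, $\theta=\mathrm{const}$ enters $\mathcal C_I$ at a time $t\sim\Lg q\Rg$, where $\pa_-(r^{1/2}v)\preceq\Lg q\Rg^{-1/2}$. Integrating along it gives $\pa_-v\preceq t^{-1/2}\Lg q\Rg^{-1/2}$. The same bound holds for $r^{-1}\pa_\theta v$ and for $\pa_+v=(2L_0v+q\pa_-v)/(t+r)$, by \eqref{eq:rough}. This proves the second estimate in \eqref{eq:X}. The first follows by integrating in $r$. Each step used finitely many derivatives, which gives the last assertion.
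\end{proof}

Now fix $c>0$ and let $q=r-ct$. We denote by $\mathcal S^\mu$ the class of functions of $(t,q)$ on $\{t\ge2/c,\ |q|\le\frac12\}$ with $|\pa_t^j\pa_q^kf|\lesssim t^{\mu-j}$ for all $j,k$.

\begin{lem}[Prescribing the profile]\label{lem:profile}
For every real $V\in C^\infty([-\frac12,\frac12])$ there is a radial solution of $\square_cW=0$, with data in $\mathcal D$, such that $W-t^{-1/2}V(q)\in\mathcal S^{-3/2}$.
\end{lem}

\begin{proof}
Extend $\sqrt{2c}\,V$ to $\tilde V\in C_c^\infty(-1,1)$. The Abel operator $\mathcal Ik(q)=\int_0^\infty k(q+s)s^{-1/2}ds$ satisfies $\mathcal I^2k=\pi\int_q^\infty k$. Let $k$ be $-\pi^{-1}\mathcal I\tilde V'$, cut off smoothly to the left of $-\frac12$ so that $k\in C_c^\infty(-1,1)$. Then $\mathcal Ik=\tilde V$ on $[-\frac12,\infty)$. The function $U=\varrho^{-1}(k(\varrho-ct)-k(-\varrho-ct))$ is a smooth radial wave of speed $c$ in $\R^3$. Hence $W=\frac12\int_\R U(t,\sqrt{r^2+x_3^2})\,dx_3$ is a radial wave in $\R^2$ with data in $\mathcal D$. For $ct\ge2$ and $|q|\le\frac12$,
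\[
W=\int_0^{3/2}k(q+s)\,s^{-\frac12}(2ct+2q+s)^{-\frac12}\,ds .
\]
The claim follows on expanding the last factor.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

Insert the formal series $\sum_{k\ge1}\ve^ku_k$ into \eqref{eq:sys}. Then $u_1$ is the free wave with data $d$. For $k\ge2$, $u_k$ has zero data and solves $\square_{c_I}u_k^I=F_{I,k}$, where $F_{I,k}$ is a polynomial in $\pa u_l,\pa^2u_l$ with $l<k$.

\begin{lem}\label{lem:taylor}
Under \eqref{eq:null} we have $u_k^I\in\mathcal X_I$ for all $k$ and $I$. Each constant is controlled by one Sobolev norm of $d$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:decay} and induction, it suffices to show $F_{I,k}\in\mathcal Y_I$. Every term has at least two factors which obey the second bound in \eqref{eq:X}. This gives the first estimate in \eqref{eq:Y}. In $\mathcal C_I$ all factors are $\preceq t^{-1/2}\Lg q_I\Rg^{-1/2}$, and those with a speed other than $c_I$ are $\preceq t^{-1}$. This gives the second estimate for all terms of degree at least three, and for the quadratic terms which contain another speed.

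The remaining terms are the null forms \eqref{eq:quad}, \eqref{eq:null}, evaluated on two functions in $\mathcal X_I$. Applying $\Ga^\alpha$ produces sums of such terms (see \cite[Lemma 4.1]{ST01}). Let $X=(-c_I,x/r)$ and $v\in\mathcal X_I$. Since $t(\pa_t+c_I\pa_r)=L_0-q_I\pa_r$, we have in $\mathcal C_I$
\[
\pa_iv-X_i\pa_rv\preceq t^{-1},\qquad \pa_{ij}v-X_iX_j\pa_r^2v\preceq t^{-1}.
\]
The leading terms cancel by \eqref{eq:null}, and the rest is $\preceq t^{-3/2}\Lg q_I\Rg^{-1/2}$.
\end{proof}

Fix $B\ge1$ and an integer $M\ge9$, to be chosen. We work on $0\le t\le B^2\tau_\ve$, with $\ve$ so small that $B^2\tau_\ve\le\ve^{-3}$. Put $u_{\rm app}=\sum_{k\le M}\ve^ku_k$. By Lemma \ref{lem:taylor} with $\eta=\frac16$,
\begin{equation}\label{eq:mu}
\mu(t):=\sum_{|\beta|\le4}\|\pa^\beta\pa u_{\rm app}\|_\infty
\le C\ve\Lg t\Rg^{-\frac12}+C_M\ve^2\Lg t\Rg^{-\frac13}\le2C\ve\Lg t\Rg^{-\frac12}.
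\end{equation}
The constant $C$ depends only on $\|d\|_7$ and the speeds, and not on $M$. By Taylor's formula and the support property, $u_{\rm app}$ solves \eqref{eq:sys} up to an error $\mathcal R$ with $\|\mathcal R\|_{H^3}\le C_M\ve^{M+1}\Lg t\Rg\le\ve^3$.

Let $u$ be the local smooth solution. The difference $v=u-u_{\rm app}$ has zero data and solves
\begin{align*}
\square_{c_I}v^I-g^{ij}_{IJ}(\pa u)\pa_{ij}v^J={}&\big(g^{ij}_{IJ}(\pa u)-g^{ij}_{IJ}(\pa u_{\rm app})\big)\pa_{ij}u_{\rm app}^J\\
&+h_I(\pa u)-h_I(\pa u_{\rm app})-\mathcal R_I .
\end{align*}
Let $E=\|\pa v\|_{H^3}$, and suppose $E\le\ve^3$ up to time $t$. The right side has $H^3$ norm $\lesssim(\mu+\ve^3)E+\|\mathcal R\|_{H^3}$. Solving for $\pa_t^2v$ gives $\|\pa^2v\|_{H^2}\lesssim E+\|\mathcal R\|_{H^3}$. Therefore $\|\pa(g(\pa u))\|_\infty\lesssim\mu+\ve^3$, and the commutators $[\na^\beta,g(\pa u)]\pa^2v$ with $|\beta|\le3$ obey in $L^2$ the same bound as the right side. The energy inequality for symmetric systems gives
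\[
E(t)\lesssim\int_0^t\big((\mu+\ve^3)E+\|\mathcal R\|_{H^3}\big)\,ds ,
\]
with a constant depending only on the system. By \eqref{eq:mu} and Gronwall's inequality,
\[
E(t)\le C_M\ve^{M-5}\exp(C_*\ve\sqrt t)\le C_M\ve^{M-5-C_*B},
\]
where $C_*$ depends only on the system and $\|d\|_7$. Choose $M\ge C_*B+9$. Then $E\le C_M\ve^4$, which improves the assumption for small $\ve$. The standard continuation criterion gives $T(\ve d)\ge B^2\tau_\ve$.

The required smallness of $\ve$ depends only on $B$ and $\|d\|_m$, where $m$ is determined by $M$. Since $B$ is arbitrary, both assertions of Theorem \ref{thm:lower} follow. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:growth}}

Fix $0<c<1$ and $\kappa_0=\sqrt{1-c^2}/8$. Let $W$ and $Z$ be the radial waves given by Lemma \ref{lem:profile} for $V=q^4/12$ and $V=-q$. Thus
\begin{equation}\label{eq:WZ}
W_r\in\mathcal S^{-\frac12},\qquad W_{rr}-t^{-\frac12}q^2\in\mathcal S^{-\frac32},\qquad Z_r+t^{-\frac12}\in\mathcal S^{-\frac32}.
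\end{equation}
Choose $\ve_0\le\frac12$ so that $\ve_0|\na^2W|\le\frac12$ everywhere, in operator norm. From now on $0<\ve<\ve_0$.

With $(w^1,w^2,w^3)=\ve(\pa_1W,\pa_2W,Z)$, the last equation of \eqref{eq:model} becomes $P\phi=Q(w^6,y)$, where
\begin{equation}\label{eq:P}
P\phi=\pa_{tt}\phi-\na\cdot\big((\mathrm{Id}+\ve\operatorname{cof}\na^2W)\na\phi\big)-\ve Q(Z,\phi).
\end{equation}
Suppose that $P\phi=G$, that $\phi$ has zero data, and that $G$ is supported in $\{|x|\le1+t\}$. Outside this cone $P=\square$, so $\phi$ is supported there too. The derivatives of $W$ and $Z$ are $O(\Lg t\Rg^{-1/2})$. Hence the energy inequality and Poincar\'e's inequality give
\begin{equation}\label{eq:crude}
\Lg t\Rg^{-1}\|\phi(t)\|_2\lesssim\|\pa\phi(t)\|_2\lesssim\exp(C_1\ve\sqrt t)\int_0^t\|G(s)\|_2\,ds ,
\end{equation}
with $C_1$ depending only on $W$ and $Z$.

For $\ff=(f^4,f^5,f^6)\in\mathcal D$, let $w^4,w^5,w^6$ be the waves of speed $c$ with these data. Solve $\square y=Q(w^4,w^5)$ and $P\phi=Q(w^6,y)$ with zero data, and denote the result by $\phi=\Theta_\ve(\ff)$. The map $\Theta_\ve$ is trilinear. The quantity
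\[
\mathcal N(\ve,T,\ff)=\|\Theta_\ve(\ff)\|_{L^2([T-1,T]\times\R^2)}
\]
is continuous in $(\ve,\ff)$.

\begin{prop}[Amplification]\label{prop:amp}
For each integer $n\ge0$ there is $M_n$ with the following property. If $0<\ve<\ve_0$, $T\ge3$ and $\ve\sqrt T\ge M_n\log T$, then there is $\ff\in\mathcal D$ with
\[
\|\ff\|_n\le T^{-1},\qquad \mathcal N(\ve,T,\ff)\ge\exp(\kappa_0\ve\sqrt T).
\]
\end{prop}

We prove this in Section 5. Let $d(\ff)$ be the data for \eqref{eq:model}--\eqref{eq:z} which consist of the data of $(\pa_1W,\pa_2W,Z)$, of $\ff$, and of zero data for $y,\phi,z$. The solution of \eqref{eq:model} with data $\ve d(\ff)$ is global and has $\phi=\ve^3\Theta_\ve(\ff)$.

\subsection{The system}
For each of the eight unknowns $U$ in \eqref{eq:model}, introduce new unknowns $U_1,U_2$ standing for $\pa_1U,\pa_2U$, and impose the differentiated equations. In them we write, for example,
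\[
\pa_kQ(w^1,\pa_2\phi)=Q(w^1,\pa_2\phi_k)+Q(w^1_k,\phi_2).
\]
Write the last term of \eqref{eq:z} as $Q(\phi,\phi_2)$. The resulting 25 equations have the form \eqref{eq:Qsys}, and this is the system of Theorem \ref{thm:main}. We give $U_k$ the differentiated data of $U$, and still write $d(\ff)$. The first 24 equations split into three successive linear systems, each with a strictly hyperbolic scalar principal part. By uniqueness, every smooth solution with data $\ve d(\ff)$ has $U_k=\pa_kU$ and solves \eqref{eq:model}--\eqref{eq:z}.

\begin{lem}[Blow-up criterion]\label{lem:virial}
There is $T_0$ such that, if $T\ge T_0$ and $\ve^3\mathcal N(\ve,T,\ff)>T^5$, then $T(\ve d(\ff))\le T+1$.
\end{lem}

\begin{proof}
Suppose that $z$ is smooth on $[0,T+1]\times\R^2$. On a compact backward light cone contained in $\{|x|>1+t\}$ we have $\phi=0$, hence $|\square z|\le C|\pa z|$. The local energy inequality gives $z=0$ there. So $z$ is supported in $\{|x|\le1+t\}$.

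Since $Q(v,v')=\pa_2(v'\pa_1v)-\pa_1(v'\pa_2v)$, we have $\int x_1Q(v,v')\,dx=\int v'\pa_2v\,dx$. Thus $J(t)=\int x_1z\,dx$ satisfies
\[
J''=\|\pa_2z\|_2^2+\|\pa_2\phi\|_2^2,\qquad J(0)=J'(0)=0 .
\]
By Poincar\'e's inequality, $|J|\lesssim T^3\|\pa_2z\|_2$. With $\varpi=T+1-t$, two integrations by parts give
\[
\int_0^{T+1}\varpi^4J''\,dt=12\int_0^{T+1}\varpi^2J\,dt\le\int_0^{T+1}\varpi^4\|\pa_2z\|_2^2\,dt+CT^7 .
\]
Hence $\int_0^T\|\pa_2\phi\|_2^2\,dt\le CT^7$, and so $\int_0^T\|\phi\|_2^2\,dt\le CT^9$. For large $T$ this contradicts the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
Given $n$, let $B_n=\max(3M_n,19/\kappa_0)$ and $T=B_n^2\tau_\ve$. For small $\ve$ we have $T\le\ve^{-3}$ and $\ve\sqrt T=B_n\log(1/\ve)$. Therefore
\begin{equation}\label{eq:choice}
\ve\sqrt T\ge M_n\log T,\qquad \tfrac18\ve^3\exp(\kappa_0\ve\sqrt T)\ge\tfrac18\ve^{-16}>T^5 .
\end{equation}
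Take $n=m+1$. Proposition \ref{prop:amp} and Lemma \ref{lem:virial} give $\ff$ with $\|\ff\|_{m+1}\le1$ and $T(\ve d(\ff))\le B_n^2\tau_\ve+1$. The norm $\|d(\ff)\|_m$ is bounded by a constant depending only on $m$. Dividing $\ve$ by this constant proves (i).

\subsection{Fixed data}
Trilinearity gives, for any $\ff$ and $\ff_*$,
\[
\Theta_\ve(\ff)=\sum_{s\in\{0,1\}^3}(-1)^{3-|s|}\,\Theta_\ve\big(\ff_*+(s_1f^4,s_2f^5,s_3f^6)\big).
\]
So, under the hypotheses of Proposition \ref{prop:amp}, every $\ff_*\in\mathcal D$ lies within $\|\cdot\|_n$-distance $1/T$ of some $\ff'$ with
\begin{equation}\label{eq:dense}
\mathcal N(\ve,T,\ff')\ge\tfrac18\exp(\kappa_0\ve\sqrt T).
\end{equation}
For integers $k\ge\max(T_0,1/\ve_0)$ define
\begin{align*}
\mathcal U_{\ve,k}&=\{\ff:\ \ve^3\mathcal N(\ve,T,\ff)>T^5\exp(\kappa_0\ve\sqrt T/2)\text{ for some }T\ge k\},\\
\mathcal V_k&=\{\ff:\ \ve^3\mathcal N(\ve,T,\ff)>T^5\text{ for some }\ve<1/k\text{ and }T_0\le T\le\nu(\ve)\tau_\ve-1\}.
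\end{align*}
These sets are open in $\mathcal D$. Letting $T\to\infty$ in \eqref{eq:dense} shows that $\mathcal U_{\ve,k}$ is dense. Taking $T=B_n^2\tau_\ve$, letting $\ve\to0$ and using \eqref{eq:choice} shows that $\mathcal V_k$ is dense. By Baire's theorem, some $\ff$ belongs to all $\mathcal V_k$ and to all $\mathcal U_{\ve,k}$ with $\ve\in(0,\ve_0)$ rational. Put $d=d(\ff)$.

The sets $O_k=\{\ve\in(0,\ve_0):\ff\in\mathcal U_{\ve,k}\}$ are open and contain all rational points. By Lemma \ref{lem:virial}, $T(\ve d)<\infty$ on $O_k$. Membership in $\mathcal V_k$ gives $\ve<1/k$ with $T(\ve d)\le\nu(\ve)\tau_\ve$. This proves Theorem \ref{thm:main}(ii).

If $\ve\in\bigcap_kO_k$, Poincar\'e's inequality gives times $t\to\infty$ with $\|\na\phi(t)\|_2\ge\exp(\kappa_0\ve\sqrt t/2)$. This is the lower bound of Theorem \ref{thm:growth}.

Finally, let $d\in\mathcal D$ be arbitrary data for \eqref{eq:model}. The derivatives of $w$ are $O(\ve\Lg t\Rg^{-1/2})$. So for small $\ve$ the equations for $y$ and $\phi$ are linear and uniformly hyperbolic, and the solution is global. The energy inequality gives $\|\pa y\|_2\lesssim\ve(1+\ve\sqrt t)$, and then $\|\pa\phi\|_2\lesssim\ve(1+\ve\sqrt t)^2\exp(C\ve\sqrt t)$. This completes the proof of Theorem \ref{thm:growth}. \qed

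\section{Proof of the amplification estimate}

We fix the parameters in the following order. Given $n$, set $\kappa=\kappa_0/(3n+9)$, and choose an integer $K\ge10$ with
\begin{equation}\label{eq:K}
4+C_1/\kappa-2K/5\le-2 .
\end{equation}
Put
\[
\Lambda=\ve\sqrt T,\qquad \ell=\lceil\exp(\kappa\Lambda)\rceil,\qquad \delta=\ell^{-\frac34},\qquad t_0=T/2+2 .
\]
In this section $C$ may depend on $c,W,Z,n,K$ and on the number of derivatives taken, but not on $\ve$, $T$ or $M_n$. We write $A\lessapprox B$ if $|A|\le T^CB$. The hypothesis $\Lambda\ge M_n\log T$ implies $T\ge\Lambda\ge M_n$ and $\ell\ge T^{\kappa M_n}$. We choose $M_n$ last. Thus $\Lambda$ and $T$ are as large as we please, and each of the finitely many powers $T^C$ below is at most $\ell^{1/100}$.

A function on $[T/2,T]$ is called \emph{tame} if it and each of its derivatives is $\lessapprox1$. Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.

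In polar coordinates the transpose of \eqref{eq:P} is
\begin{gather*}
P^*=P_0-b\,\pa_\theta^2+\gamma\,\pa_\theta,\qquad P_0=\pa_t^2-r^{-1}\pa_r(ra\,\pa_r),\\
a=1+\frac{\ve W_r}r,\qquad b=\frac{1+\ve W_{rr}}{r^2},\qquad \gamma=\frac{\ve Z_r}{r}.
\end{gather*}
Waves with angular dependence $e^{i\ell\theta}$ are governed by the Hamiltonian $H(t,r,p)=\sqrt{ap^2+b}$.

\subsection{A trapped ray}

\begin{lem}\label{lem:ray}
The equations $\dot\rho=H_p$, $\dot p=-H_r$ have a solution on $[T/2,T]$ with
\begin{equation}\label{eq:ray}
|\rho-ct|\lesssim\Lambda^{-1},\qquad |\dot\rho-c|\lesssim T^{-1},\qquad \rho H=(1-c^2)^{-\frac12}+O(T^{-1}).
\end{equation}
The functions $\rho$, $p$, $H^{\pm1}$ and $H_{pp}^{-1}$, and all partial derivatives of $H$ along the ray, are tame. So is every solution of the linearized equations with data of size $O(1)$ at $t_0$.
\end{lem}

\begin{proof}
The map $p\mapsto\dot\rho=ap/H$ is a diffeomorphism onto $\{\dot\rho^2<a\}$, and $b/H^2=1-\dot\rho^2/a$. Using $\dot H=H_t$, we see that Hamilton's equations are equivalent to
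\[
\ddot\rho=-\frac12\Big(1-\frac{\dot\rho^2}a\Big)(a\pa_r+\dot\rho\,\pa_t)\log b+\frac{\dot\rho}a(a_t+\dot\rho a_r)-\frac{\dot\rho^2}{2a^2}(aa_r+\dot\rho a_t).
\]
By \eqref{eq:WZ}, we have $a-1\in\mathcal S^{-3/2}$ and $\log b+2\log r-\ve t^{-1/2}q^2\in\mathcal S^{-1}$, uniformly in $\ve$. So $q=\rho-ct$ solves $\ddot q=\mathcal F(t,q,\dot q)$, where
\begin{gather*}
\mathcal F(t,q,v)=-\ve t^{-\frac12}\mu(v)q+\mathcal E(t,q,v),\\
\mu(v)=\big(1-(c+v)^2\big)\big(1-c(c+v)\big),\qquad |\pa_t^j\pa_{q,v}^\alpha\mathcal E|\lesssim t^{-1-j},
\end{gather*}
for $|q|\le\frac12$ and $|v|\le\frac12(1-c)$. Note that $\mu(0)>0$. Put $\Omega=\ve^{1/2}T^{-1/4}\le1$, so that $\Omega^2T=\Lambda$.

By the contraction principle, $\mathcal F(t,q_*,0)=0$ has a solution $q_*(t)$ with $|q_*^{(j)}|\lesssim\Lambda^{-1}T^{-j}$ for $j\le2$. The function $k(t)=-\mathcal F_q(t,q_*,0)$ satisfies $k\sim\Omega^2$ and $|\dot k|\lesssim k/T$. In the region $|q-q_*|\lesssim\Omega/\Lambda$, $|v|\lesssim1/T$ we have
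\begin{equation}\label{eq:Fder}
|\mathcal F_v|\lesssim\frac{\Omega^2}\Lambda+\frac1T\lesssim\frac1T,\qquad
|\mathcal F_q+k|\lesssim\Omega^2|v|+\frac{|q-q_*|+|v|}T\lesssim\frac\Omega T .
\end{equation}
Solve the equation with $(q,\dot q)=(q_*,\dot q_*)$ at $t=T/2$. Let $Y=q-q_*$ and $e=(\dot Y^2+kY^2)^{1/2}$. As long as $e\le1/T$, the solution lies in the above region. There \eqref{eq:Fder} gives
\[
|\ddot Y+kY|\lesssim\frac eT+\frac1{\Lambda T^2},\qquad\text{hence}\qquad \dot e\lesssim\frac eT+\frac1{\Lambda T^2}.
\]
Thus $e\lesssim(\Lambda T)^{-1}$, and the bootstrap closes on $[T/2,T]$. This proves the first two bounds in \eqref{eq:ray}. The third follows from $\rho^2H^2=(1+\ve W_{rr})/(1-\dot\rho^2/a)$. In particular $H\sim p\sim T^{-1}$ and $H_{pp}=ab/H^3\sim T$. Differentiating the equations gives the stated tameness.

The linearized equations are
\begin{equation}\label{eq:jacobi}
\dot\eta=H_{pr}\eta+H_{pp}\zeta,\qquad \dot\zeta=-H_{rr}\eta-H_{pr}\zeta .
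\end{equation}
Their first component solves $\ddot\eta=\mathcal F_q\eta+\mathcal F_v\dot\eta$. By \eqref{eq:Fder}, the logarithmic derivative of $|\dot\eta|^2+k|\eta|^2$ is $O(1/T)$. Since $k\gtrsim1/T$, we get $|\eta|+|\dot\eta|\lessapprox1$. By \eqref{eq:jacobi}, $\eta$ and $\zeta$ are tame.
\end{proof}

\subsection{The Gaussian beam}
Write $X=(t,x)$, and set
\[
x_0=(\rho(t_0),0),\qquad X_0=(t_0,x_0),\qquad \Xi=(-H,\,p,\,1/\rho)|_{t=t_0}.
\]

\begin{lem}\label{lem:beam}
There is a smooth function $\psi$ on $[T/2,T]\times\R^2$, supported in $\{|r-ct|\le\frac12\}$, such that
\begin{align}
&P^*\psi\lessapprox\ell^{2-2K/5},\qquad \psi\lessapprox1,\qquad \pa_t\psi\lessapprox\ell;\label{eq:b1}\\
&|\psi|+|\pa_t\psi|\lessapprox\ell\exp(-2\kappa_0\Lambda)\qquad\text{for }t\ge T-1;\label{eq:b2}\\
&\psi(X)=e^{i\ell\,\Xi\cdot(X-X_0)}\big(1+O(T^C\ell^{-\frac12})\big)\qquad\text{for }|X-X_0|\le T^4\delta .\label{eq:b3}
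\end{align}
\end{lem}

\begin{proof}
For functions $\Phi$ and $A$ of $(t,r)$,
\begin{equation}\label{eq:conj}
\begin{gathered}
e^{-i\ell(\theta+\Phi)}P^*\big(e^{i\ell(\theta+\Phi)}A\big)=\ell^2(a\Phi_r^2+b-\Phi_t^2)A+i\ell\,\mathcal TA+P_0A,\\
\mathcal T=2\Phi_t\pa_t-2a\Phi_r\pa_r+(P_0\Phi)+\gamma .
\end{gathered}
\end{equation}
Put $s=r-\rho(t)$.

\emph{The phase.} We seek $\Phi=\sum_{j=0}^K\Phi_j(t)s^j/j!$, with $\Phi_1=p$, such that the Taylor series of $\Phi_t+H(t,r,\Phi_r)$ in $s$ vanishes through order $K$. At order $0$ this says $\dot\Phi_0=p\dot\rho-H$, and we take $\Phi_0(t_0)=0$. Order $1$ is Hamilton's equation. Order $2$ is
\[
\dot\Phi_2+H_{rr}+2H_{pr}\Phi_2+H_{pp}\Phi_2^2=0 .
\]
Let $(\eta,\zeta)$ solve \eqref{eq:jacobi} with value $(1,i)$ at $t_0$. Then $\operatorname{Im}(\bar\eta\zeta)\equiv1$, so $|\eta|^{-1}\le|\zeta|$ and $\eta^{-1}$ is tame. The function $\Phi_2=\zeta/\eta$ solves the last equation, and
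\[
\operatorname{Im}\Phi_2=|\eta|^{-2},\qquad H_{pr}+H_{pp}\Phi_2=\dot\eta/\eta .
\]
At order $j\ge3$ the equation is $\dot\Phi_j+j(\dot\eta/\eta)\Phi_j=R_j$, where $R_j$ is a polynomial in $\Phi_2,\dots,\Phi_{j-1}$ with tame coefficients. The solution $\Phi_j=\eta^{-j}\int_{t_0}^t\eta^jR_j$ is tame. By Taylor's theorem, for $|s|\le\ell^{-2/5}$,
\begin{equation}\label{eq:eik}
a\Phi_r^2+b-\Phi_t^2\lessapprox|s|^{K+1},\qquad \operatorname{Im}\Phi\ge T^{-C}s^2 .
\end{equation}

\emph{The amplitude.} Let $\mathsf v=-a\Phi_r/\Phi_t$. Since $rP_0\Phi=\pa_t(r\Phi_t)+\pa_r(r\Phi_t\mathsf v)$, we have
\[
\frac{\mathcal T}{2\Phi_t}=\pa_t+\mathsf v\pa_r+\frac12\pa_r\mathsf v+\frac{(\pa_t+\mathsf v\pa_r)(r\Phi_t)}{2r\Phi_t}+\frac\gamma{2\Phi_t}.
\]
On the ray, $\Phi_t=-H$, $\mathsf v=\dot\rho$ and $\pa_r\mathsf v=\dot\eta/\eta$. Define
\[
\mathcal G(t)=\exp\int_{t_0}^t\frac{\gamma}{2H}\,dt',
\]
with the integrand evaluated on the ray. Let $A=\sum_{j\le K}A^{(j)}(t)s^j$. The coefficient of $s^j$ in the Taylor series of $(2\Phi_t\mathcal G)^{-1}\mathcal T(\mathcal GA)$ is
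\[
\dot A^{(j)}+\Big[\big(j+\tfrac12\big)\frac{\dot\eta}\eta+\frac12\frac{d}{dt}\log(\rho H)\Big]A^{(j)}
\]
plus a linear combination of $A^{(0)},\dots,A^{(j-1)}$ with tame coefficients. The integrating factor $\eta^{j+1/2}(\rho H)^{1/2}$ and its inverse are tame, and so is $\dot{\mathcal G}/\mathcal G$. We can therefore solve successively
\[
i\mathcal T(\mathcal GA_k)+P_0(\mathcal GA_{k-1})=O(s^{K+1}),\qquad 0\le k\le K,\quad A_{-1}=0,
\]
by polynomials $A_k$ in $s$ of degree at most $K$ with tame coefficients. We take $A_0=1$ and $A_k=0$ ($k\ge1$) at $t=t_0$. Set
\[
\psi=\chi(\ell^{\frac25}s)\,e^{i\ell(\theta+\Phi)}\,\mathcal G(t)\sum_{k=0}^K\ell^{-k}A_k .
\]

\emph{The estimates.} By \eqref{eq:WZ} and \eqref{eq:ray},
\[
\frac\gamma{2H}=-\tfrac12\sqrt{1-c^2}\;\ve t^{-\frac12}\big(1+O(T^{-1})\big).
\]
Hence $\mathcal G\le2$ on $[T/2,T]$. Since $1-2^{-1/2}>\frac14$, we also have $\mathcal G\le\exp(-2\kappa_0\Lambda)$ on $[T-1,T]$. This gives the bounds on $\psi$ and $\pa_t\psi$. By \eqref{eq:conj} and \eqref{eq:eik}, the terms of $P^*\psi$ in which the cutoff is not differentiated are $\lessapprox\ell^2|s|^{K+1}+\ell^{-K}$. The other terms carry a factor $\exp(-T^{-C}\ell^{1/5})$. This proves \eqref{eq:b1}. Finally, $\theta+\Phi$ vanishes at $X_0$ and has gradient $\Xi$ there. As $\ell\delta^2=\ell^{-1/2}$, Taylor expansion gives \eqref{eq:b3}.
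\end{proof}

\subsection{A source from three slow waves}
We extend $\Theta_\ve$ to complex data by trilinearity.

\begin{lem}\label{lem:seed}
There are smooth complex data $\ff$, supported in the unit disk, with $\|\ff\|_n\lessapprox\ell^{n+1}$, and a smooth function $\tilde G$ supported in $\{|X-X_0|\le T^4\delta\}$, such that the source $G=Q(w^6,y)$ generated by $\ff$ satisfies
\begin{equation}\label{eq:seed}
\tilde G\lessapprox\ell^2,\qquad \sup_{0\le t\le T}\|G-\tilde G\|_2\lessapprox\ell^{3-K},\qquad \Big|\iint\tilde G\psi\,dx\,dt\Big|\ge\ell^{-\frac14}.
\end{equation}
\end{lem}

\begin{proof}
\emph{The phases.} Define a small angle $\vartheta>0$ by $\sin\vartheta=1/(2ct_0)$. Let
\[
\omega_4=(\cos\vartheta,\sin\vartheta),\qquad \omega_5=(\cos\vartheta,-\sin\vartheta),\qquad \omega_6=(1,0),
\]
and put
\[
\varphi_j=\omega_j\cdot(x-x_0)-c(t-t_0),\qquad \sigma_j=\omega_j^\perp\cdot(x-x_0).
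\]
The linear map $X-X_0\mapsto(\varphi_4,\varphi_5,\varphi_6)$ has determinant $\pm2c\sin\vartheta(1-\cos\vartheta)$, which is of size $T^{-3}$. So the parallelepiped $\Pi=\{|\varphi_j|\le\delta,\ j=4,5,6\}$ has diameter $\lesssim T^3\delta$ and volume $\sim T^3\delta^3$.

Define real numbers $\lambda_j$ by $\sum_j\lambda_j\varphi_j=-\ell\,\Xi\cdot(X-X_0)$. Explicitly, with $H,p,\rho$ taken at $t_0$,
\begin{gather*}
(\lambda_4+\lambda_5)(1-\cos\vartheta)=-\ell(H/c-p),\qquad (\lambda_4-\lambda_5)\sin\vartheta=-\ell/\rho,\\
\lambda_4+\lambda_5+\lambda_6=-\ell H/c .
\end{gather*}
By \eqref{eq:ray}, $H/c-p=H(1/c-c+O(T^{-1}))\sim T^{-1}$. It follows that
\begin{equation}\label{eq:lambda}
-\lambda_4\sim-\lambda_5\sim\lambda_6\sim\ell T .
\end{equation}

\emph{The packets.} In the coordinates $(t,\varphi_j,\sigma_j)$ we have $\square_c=-2c\,\pa_t\pa_\varphi+\mathcal L$, where $\mathcal L=\pa_t^2-c^2\pa_\sigma^2$. Set
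\begin{gather*}
\beta_0=\chi(10\sigma),\qquad \beta_k=\frac1{2c}\int_0^t\mathcal L\beta_{k-1}\,dt',\qquad k_j(\varphi)=(i\lambda_j)^{-K}e^{i\lambda_j\varphi}\chi(\varphi/\delta),\\
\tilde w^j=\sum_{k=0}^Kk_j^{(K-k)}(\varphi_j)\,\beta_k(t,\sigma_j).
\end{gather*}
The sum telescopes, so that $\square_c\tilde w^j=k_j\,\mathcal L\beta_K$. Thus $\pa^\alpha\square_c\tilde w^j\lessapprox\ell^{|\alpha|-K}$ for $0\le t\le T$. Moreover $\tilde w^j=e^{i\lambda_j\varphi_j}B_j$, where $B_j$ is supported in $\{|\varphi_j|\le\delta,\ |\sigma_j|\le\frac1{10}\}$ and
\begin{equation}\label{eq:Bj}
\pa^\alpha B_j\lessapprox\delta^{-|\alpha|},\qquad B_j-\chi(\varphi_j/\delta)\chi(10\sigma_j)\lessapprox\ell^{-\frac14}.
\end{equation}
At $t=0$ these supports are centered at the points $x_0-ct_0\omega_j$. By \eqref{eq:ray}, these lie within $O(\Lambda^{-1})$ of $(0,-\frac12)$, $(0,\frac12)$ and $(0,0)$. Hence the supports are contained in the unit disk at $t=0$, and they are disjoint for $t\le1$.

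Let $f^j$ be the Cauchy data of $\tilde w^j$, and let $w^j$ be the exact solution with these data. Then $\|\ff\|_n\lessapprox\ell^{n+1}$. The energy inequality gives, for $t\le T$,
\begin{equation}\label{eq:werr}
\|\pa(w^j-\tilde w^j)\|_2\lessapprox\ell^{-K},\qquad \|\pa(w^j-\tilde w^j)\|_{H^2}\lessapprox\ell^{2-K}.
\end{equation}
In particular $\|\pa w^j\|_\infty\lessapprox\ell$.

\emph{The first interaction.} Put $\xi_j=\lambda_j\omega_j$, $\xi'=\xi_4+\xi_5$ and $\Psi=\lambda_4\varphi_4+\lambda_5\varphi_5$. By \eqref{eq:Bj}, $Q(\tilde w^4,\tilde w^5)=e^{i\Psi}B'$, where
\[
\pa^\alpha B'\lessapprox\ell^2\delta^{-|\alpha|},\qquad B'+(\xi_4\wedge\xi_5)B_4B_5\lessapprox\ell^{\frac74}.
\]
We have $\square(e^{i\Psi}B)=e^{i\Psi}(\mathsf m+\mathsf D)B$, with
\[
\mathsf D=2i(\Psi_t\pa_t-\xi'\cdot\na)+\square,\qquad \mathsf m=|\xi'|^2-c^2(\lambda_4+\lambda_5)^2\sim\ell^2T^2 .
\]
The size of $\mathsf m$ follows from \eqref{eq:lambda} and $c<1$. On amplitudes such as $B'$, each application of $\mathsf D/\mathsf m$ gains a factor $T^C\ell^{-1/4}$. Therefore
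\[
\tilde y=e^{i\Psi}\,\mathsf m^{-1}\sum_{k=0}^{4K-1}(-\mathsf D/\mathsf m)^kB'
\]
satisfies $\square\tilde y-Q(\tilde w^4,\tilde w^5)\lessapprox\ell^{2-K}$ and $\pa\tilde y\lessapprox\ell$. It is supported in $\operatorname{supp}B_4\cap\operatorname{supp}B_5$, so it vanishes for $t\le1$. By \eqref{eq:werr} and the energy inequality, $\|\pa(y-\tilde y)\|_2\lessapprox\ell^{2-K}$.

\emph{The second interaction.} Let $\tilde G=Q(\tilde w^6,\tilde y)$. It is supported in $\Pi$. Since $G-\tilde G=Q(w^6,y-\tilde y)+Q(w^6-\tilde w^6,\tilde y)$, the first two bounds in \eqref{eq:seed} hold. On $\Pi$ we have $\chi(10\sigma_j)=1$, and so
\[
\tilde G=e^{-i\ell\,\Xi\cdot(X-X_0)}\Big[\mathsf C\prod_{j=4}^6\chi(\varphi_j/\delta)+O(T^C\ell^{\frac74})\Big],\qquad
\mathsf C=\frac{(\xi_6\wedge\xi')(\xi_4\wedge\xi_5)}{\mathsf m}.
\]
Here $|\xi_6\wedge\xi'|=\lambda_6\ell/\rho\sim\ell^2$ and $|\xi_4\wedge\xi_5|=\lambda_4\lambda_5\sin2\vartheta\sim\ell^2T$. Thus $|\mathsf C|\sim\ell^2/T$. By \eqref{eq:b3} the oscillations of $\tilde G$ and $\psi$ cancel, and
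\[
\Big|\iint\tilde G\psi\,dx\,dt\Big|\sim\ell^2T^{-1}\cdot T^3\delta^3=T^2\ell^{-\frac14}.
\]
This gives the last bound in \eqref{eq:seed}.
\end{proof}

\subsection{Conclusion}
Let $\ff$ be as in Lemma \ref{lem:seed}, and let $\phi=\Theta_\ve(\ff)$. We have $\exp(C_1\Lambda)\le\ell^{C_1/\kappa}$, and $\tilde G=0$ for $t\le T/2+1$. So \eqref{eq:crude} and \eqref{eq:seed} give
\begin{equation}\label{eq:phi}
\sup_{t\le T}\|\phi\|_2\lessapprox\ell^{2+C_1/\kappa},\qquad \sup_{t\le T/2+1}\|\phi\|_2\lessapprox\ell^{3-K+C_1/\kappa}.
\end{equation}
Take $\varsigma\in C_c^\infty(T/2,T)$ with $\varsigma=1$ on $[T/2+1,T-1]$ and $\|\varsigma\|_{C^2}\lesssim1$. Since $P\phi=G$,
\[
\iint\tilde G\psi=\iint(\tilde G-G)\varsigma\psi+\iint\phi\,\varsigma P^*\psi+\iint\phi\,(2\varsigma'\pa_t\psi+\varsigma''\psi).
\]
By \eqref{eq:b1}, \eqref{eq:seed}, \eqref{eq:phi} and \eqref{eq:K}, the first two integrals on the right are $\lessapprox\ell^{-2}$. So is the part of the third integral where $t\le T/2+1$. In the remaining part, $t\ge T-1$, we use \eqref{eq:b2}. We obtain
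\[
\ell^{-\frac14}\le T^C\ell^{-2}+T^C\ell\exp(-2\kappa_0\Lambda)\,\mathcal N(\ve,T,\ff).
\]
Hence $\mathcal N(\ve,T,\ff)\ge\ell^{-2}\exp(2\kappa_0\Lambda)$.

Split each $f^j$ into its real and imaginary parts. One of the eight resulting real triples retains at least $\frac18$ of this lower bound. Multiply that triple by $\ell^{-n-2}$ and call the result $\ff'$. Then $\|\ff'\|_n\le T^C\ell^{-1}\le T^{-1}$. Since $\ell\le2\exp(\kappa\Lambda)$ and $(3n+9)\kappa=\kappa_0$,
\[
\mathcal N(\ve,T,\ff')\ge\tfrac18\ell^{-3n-8}\exp(2\kappa_0\Lambda)\ge2^{-3n-11}\exp\big((\kappa_0+\kappa)\Lambda\big)\ge\exp(\kappa_0\Lambda).
\]
This proves Proposition \ref{prop:amp}. \qed

\end{document}
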